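\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{{\cal T}}
\newcommand{\cP}{{\cal P}}
\newcommand{\ii}{{\rm i}}
\newcommand{\id}{{\rm Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{The KAM phenomenon for formally integrable holomorphic vector fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a germ of holomorphic vector field at the origin of $\C^n$. Suppose that it is formally conjugate to a nondegenerate combination of $l$ linear diagonal vector fields with integer eigenvalues, the coefficients being common first integrals. Stolovitch proved that many level sets of the resonant monomials persist under a hypothesis on the Lindstedt--Poincar\'e normal forms, and left open whether the formal conjugacy suffices. We show that it does when $l=2$, with no further assumption, and that the invariant sets then have density one. We show that it does not for any $l\geq 3$. The same construction disproves Herman's conjecture on analytic diophantine tori in seven or more degrees of freedom.
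\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the gap between formal and analytic integrability at a singular point. We ask whether a nondegenerate formal normal form of integrable type forces a holomorphic vector field to have many invariant analytic sets. The answer depends on the dimension of the torus of symmetries of the normal form.

\subsection{The hamiltonian framework}

Let $H(\varphi,r)=\omega_0\cdot r+O(r^2)$ be real analytic near $\TT^d\times\{0\}$, with $\omega_0$ diophantine. It is formally conjugate to its Birkhoff normal form. If the latter is nondegenerate in the sense of R\"ussmann, the torus $r=0$ is accumulated by a set of KAM tori of positive measure. Herman \cite{He} conjectured that nondegeneracy is not needed. Eliasson, Fayad and Krikorian \cite{EFK} proved that the torus is never isolated, and built Gevrey counterexamples for $d\geq4$. Analytic examples of unstable tori were given by Farr\'e and Fayad \cite{FF}. For the companion conjecture on elliptic equilibria, a proof is proposed in the preprints \cite{Ga,GS}; the first of them describes the case of tori as similar.

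\subsection{The singular framework}

Let $S_1,\dots,S_l$ be linearly independent linear diagonal vector fields on $\C^n$. Their common polynomial first integrals are generated by finitely many {\bf resonant monomials}, which are the components of the {\bf resonant map} $\pi:\C^n\to\C^p$. If the $a_j$ are common first integrals, then $\sum a_jS_j$ is tangent to the fibers of $\pi$ and linear on each of them.

Suppose that $X$ is formally conjugate to such a vector field. For $l=1$ and a nonzero linear part, Bruno's theorem \cite{Br} gives a holomorphic conjugacy under an arithmetic condition. Stolovitch extended it to commuting families \cite{St1}. For a single vector field and $l\geq2$ he proved a KAM theorem \cite[Section 4]{St3}: for $b$ in a set of positive measure, $X$ has an invariant analytic set biholomorphic to the intersection of $\pi^{-1}(b)$ with a polydisc, on which it is conjugate to a linear field. He assumes that
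\begin{itemize}
\item[(a)] $X$ is a ``good perturbation'' of a nondegenerate $X_0=\sum a_jS_j$, that is, its Lindstedt--Poincar\'e normal forms of all orders are combinations of the $S_j$;
\item[(b)] the resonant monomials are algebraically independent;
\item[(c)] $X-X_0$ has large order, and $S$ satisfies a diophantine condition.
\end{itemize}
Similar statements had been announced in \cite{St2}, with (a) replaced by the corresponding condition on the formal Poincar\'e--Dulac normal form. The remark that closes Section 4 of \cite{St3} reports that (a) could not be deduced from this condition. The recent papers \cite{MP,MPS} construct invariant sets through the singular point. We know of no work that settles the question for the other fibers.

\subsection{What the formal normal form decides}

We answer it when the $S_j$ have integer eigenvalues, so that $S$ has no small divisors of its own. For $l=2$ the formal condition suffices, (b) and (c) are superfluous, and the surviving fibers fill almost all of a small polydisc. For every $l\geq3$ there is a counterexample in which (b) and (c) hold. The obstruction is a drift across the fibers whose Taylor expansion is zero. In the hamiltonian framework, the same mechanism moves a frequency onto resonant values and destroys almost all tori.

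\section{Notation}

We use the norm $|x|=\max|x_i|$ and write $D_r=\{|x|<r\}$. We set $[Y,Z]=DZ\,Y-DY\,Z$ and $\Phi^*Y=(D\Phi)^{-1}Y\circ\Phi$. The time-one map of $U$ is $\exp U$. The letters $C,c$ denote positive constants, and $\TT=\R/2\pi\Z$.

\subsection{Weights}

{\bf From now on the $S_j$ have integer eigenvalues.} The fields $\ii S_j$ generate an isometric action of $T=\TT^l$. We write $a\cdot S=\sum a_jS_j$. A function $f$, or a vector field $Y$, has {\bf weight} $k\in\Z^l$ if $S_jf=k_jf$, or $[S_j,Y]=k_jY$, for all $j$. It is {\bf invariant} if $k=0$. On a $T$-invariant set, $Y_{(k)}$ denotes the Fourier component of weight $k$, and $\av Y=Y_{(0)}$.

For a map $\Phi=\id+v$ we put $\av\Phi=\id+\av v$, which commutes with $T$. If $\av\Phi$ is invertible, $a$ is invariant and $\Phi^*Y=a\cdot S+R$, then $\Theta=\Phi\circ\av\Phi^{-1}$ satisfies
\begin{equation}\label{normalize}
\av\Theta=\id,\qquad \Theta^*Y=(a\circ\av\Phi^{-1})\cdot S+\av\Phi_*R .
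\end{equation}

\subsection{Invariants and fibers}

Let $x^{Q}$ be the product of the components of $\pi$. Write $x=(x',x'')$, where $x'$ collects the variables dividing $x^{Q}$. Let $D''$ denote a polydisc in $x''$, centered at $0$.

\begin{lemm}\label{fibers}
An invariant holomorphic function on a $T$-invariant open set $A\times D''$ does not depend on $x''$. It is constant on each set $\pi^{-1}(b)\cap D_r\subset A\times D''$ on which $x^{Q}\neq0$.
\end{lemm}
\begin{proof}
The opposite of the weight of a variable of $x''$ is not in the cone generated by the weights of all variables. By Farkas' lemma, some real combination of the $S_j$ has nonnegative eigenvalues which are positive on $x''$. They vanish on $x'$, because $x^Q$ is invariant. Expanding in $x''$ gives the first claim.

An invariant Laurent monomial in $x'$ becomes a monomial after multiplication by a power of $x^Q$. Hence the fiber is the product of the $x''$-space and one orbit of the complexified torus in the $x'$-space. This orbit meets a polydisc in a connected set, by logarithmic convexity, and the function is locally constant on it.
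\end{proof}

Let $Z=\sum Z_i\partial_{x_i}$ be an invariant vector field on $A\times D''$, where $x^Q\neq0$. Put $z_i=Z_i(x',0)/x_i$ for the variables of $x'$, and $z_i=\partial_{x_i}Z_i(x',0)$ for the others. Fix a linear left inverse of the map sending $a\in\C^l$ to the eigenvalues of $a\cdot S$, and let $\cP Z$ be the image of $(z_i)$ under it. Then $\cP Z$ is an invariant function of $x'$, and $\cP(a\cdot S)=a$ for invariant $a$. We set
$$Z^\perp=Z-(\cP Z)\cdot S.$$
On the bounded domains used below, $|x^Q|$ and the radius of $D''$ are bounded from below, so $|\cP Z(x')|\leq C\sup_{x''}|Z(x',x'')|$.

\section{Main results}

\begin{defi}
A germ $X$ is {\bf formally integrable} if $\hat\Phi^*X=\hat a\cdot S$ for a formal diffeomorphism $\hat\Phi$ tangent to the identity and invariant formal series $\hat a=(\hat a_1,\dots,\hat a_l)$. It is {\bf nondegenerate} if the $\hat a_j$ are linearly independent over $\C$.
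\end{defi}

\begin{theo}\label{thA}
Let $l=2$, and let $X$ be holomorphic, formally integrable and nondegenerate. For every $\epsilon>0$ and all small enough $r$, there are
\begin{enumerate}
\item an open set ${\cal W}_r\subset D_r$, which is a union of sets $\pi^{-1}(b)\cap D_r$ and has volume at least $(1-\epsilon)\operatorname{vol}D_r$,
\item an injective holomorphic map $\Theta:{\cal W}_r\to\C^n$ with $|\Theta-\id|\leq\epsilon r$ and $|D\Theta-I|\leq\epsilon$,
\item a holomorphic map $\lambda:{\cal W}_r\to\C^2$, constant on the fibers of $\pi$,
\end{enumerate}
such that $\Theta^*X=\lambda\cdot S$.
\end{theo}

Thus each $\Theta(\pi^{-1}(b)\cap D_r)$ is an invariant analytic set on which $X$ is conjugate to a linear field, and the union of these sets has density one at the origin. Under (b), the set $\pi({\cal W}_r)$ has interior points, hence positive $2p$-measure. The linear part of $X$ may be Liouville, resonant or zero. In $\C^3$, the span of two diagonal fields with a resonant monomial always has a basis with integer eigenvalues, so the theorem applies to every such pair.

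\begin{theo}\label{thB}
Let $l\geq3$, $n=l+4$, $m_0\geq2$ and $\omega=(1,\omega_2,\dots,\omega_l)\in\R^l$. There are fields $S_1,\dots,S_l$ satisfying {\rm(b)}, a nondegenerate polynomial field $X_0=a\cdot S$ with $a(0)=\omega$, an entire vector field $X$ and a resonant monomial $u$ such that:
\begin{enumerate}
\item $X-X_0$ has order at least $m_0$, and $X$ is formally conjugate to $X_0$;
\item for all $b$, $r$ and $\lambda\in\C^l$, every holomorphic map $\Theta:\pi^{-1}(b)\cap D_r\to\C^n$ with $(\lambda\cdot S)\Theta=X\circ\Theta$ takes its values in the hypersurface $u=0$.
\end{enumerate}
\end{theo}

So the formal condition cannot replace (a) when $l\geq3$, even if $\omega$ is diophantine and the formal normal form is a polynomial.

\begin{theo}\label{thC}
Let $d\geq7$ and $\omega_0\in\R^d\setminus\{0\}$. There is a real analytic hamiltonian $H=\omega_0\cdot r+O(r^2)$ on $\TT^d\times\R^d$ for which almost every orbit is unbounded. In particular, the union of its invariant tori has measure zero.
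\end{theo}

For diophantine $\omega_0$, this disproves Herman's conjecture as it is stated in \cite{EFK}.

\begin{rem}
We do not treat tori with $3\leq d\leq6$, nor Herman's conjecture for elliptic equilibria, nor fields $S_j$ whose span has no integer basis.
\end{rem}

\section{Sketch of the proofs}

When $l=2$, there are no small divisors where the ratio $\mu$ of the two frequencies is not real (compare \cite{CMS}). There a contraction gives the conjugacy up to a counter-term $\Delta$, in the spirit of Moser \cite{Mo}. We must show that $\Delta=0$. Suppose that $\mu$ is a real number $\mu_0$ at the origin. An interval of length $\sigma$ contains at most $1+\sigma K^2$ fractions of denominator at most $K$. This is few enough for the Schwarz lemma to work in spite of the resonances, up to the order $c/\sigma$. Hence $\Delta$ is of size roughly $\exp(-c/|\mu-\mu_0|)$ in a half-plane, and the Phragm\'en--Lindel\"of principle makes it vanish. The idea that small resonant holes do not screen the origin is Krikorian's \cite{Kr}. We implement it with explicit harmonic weights, which lose nothing in the exponent.

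When $l\geq3$, there are enough complex resonances $\tau$ for a series $\sum A_\tau/(s-\tau)$ with very small coefficients to vanish inside an annulus and not outside. Such series go back to Wolff \cite{Wo} and were studied by Denjoy, Beurling and Gonchar; see \cite{Si}. We build vector fields for which the constant $1$ is a derivative along the flow at each resonance. Any such series can then be realized as a drift, or as a correction to a frequency.

\section{Solution of the cohomological equation}

Until the end of Section \ref{sec-exist}, $X$ is as in Theorem \ref{thA}.

\subsection{Rescaling}

Let $e$ be the order of $\hat a$; we may assume that it is the order of $\hat a_2$. Let $q$ be the leading homogeneous part of $\hat a_2$, and put $\hat a_t(x)=t^{-e}\hat a(tx)$. Expand
$$\hat a_1(tx)/\hat a_2(tx)=\mu_0(x)+t\mu_1(x)+\cdots .$$
Each $\mu_i$ is an invariant rational function, homogeneous of degree $i$ and regular where $q\neq0$. There are two cases.
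\begin{itemize}
\item[I.] $\mu_0$ is not a real constant. We set $m=1$.
\item[II.] $\mu_0$ is a real constant. By nondegeneracy there is a first $m\geq1$ with $\mu_m\not\equiv0$.
\end{itemize}
Let $W(\delta)$ be the set of $x\in D_{2-\delta}$ such that $|x^Q|>\delta$, $|q|>\delta$, and $|\Im\mu_0|>\delta$ in case I, or $|\mu_m|>\delta$ in case II. It is $T$-invariant and has the form $A\times D''$.

Fix $0<\epsilon<1/10$. The constants $C,c$ depend only on $\epsilon$, $S$ and the leading terms just introduced. We next choose an integer $d_0$, large in terms of these. Finally, $t$ is small in terms of all previous choices.

After the change of coordinates given by a Taylor polynomial of $\hat\Phi$, the map $\hat\Phi_t(x)=t^{-1}\hat\Phi(tx)$ is $\id+O(t^{d_0+1})$. The field $X_t(x)=t^{-e-1}X(tx)$ satisfies $\hat\Phi_t^*X_t=\hat a_t\cdot S$. Let $a^0$ be the truncation of $\hat a_t$ at order $d_0$ in $t$. Then
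$$X_t=N_0+R_0,\qquad N_0=a^0\cdot S,\qquad R_0=O(t^{d_0+1}).$$
We put $\mu=a^0_1/a^0_2$.

\subsection{The cohomological equation}

If $a$ is invariant and $U$ has weight $k$, then $[a\cdot S,U]=(k\cdot a)U-(Da\,U)\cdot S$. The last term is a nilpotent operator of $U$. So, as in \cite{St3}, for $B$ of weight $k$ the unique solution of weight $k$ of $[a\cdot S,U]=B$, where $k\cdot a\neq0$, is
\begin{equation}\label{cohom}
U=\frac{B}{k\cdot a}+\frac{(Da\,B)\cdot S}{(k\cdot a)^2}.
\end{equation}

\subsection{A conjugacy with a counter-term}

Put $\eta=|t|^{3m}$. Let $\Omega$ be the set of $(t,x)$ with $t\neq0$ small, $x\in W(3\epsilon)$ and $|\Im\mu(t,x)|>\eta$. On $\Omega$ we have $|k\cdot a^0|\geq c\eta|k|$ for all $k\in\Z^2$.

\begin{prop}\label{counter}
There are holomorphic $\Theta=\id+v$, $\lambda$ and $\Delta$ on $\Omega$, with $\lambda$ and $\Delta$ invariant and $|v|\leq\eta^3$, such that
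\begin{equation}\label{conj}
D\Theta\,(\lambda\cdot S)=X_t\circ\Theta-\Delta .
\end{equation}
Moreover, let $(t,x)\in\Omega$, let $\Gamma=Tx'\times D''_{2-3\epsilon}$, and let $\Gamma^+$ be the $\eta^2$-neighborhood of $\Gamma$. Suppose that on $\Gamma^+$ we have holomorphic data with
$$\Phi^*X_t=a'\cdot S+R',\qquad a'\text{ invariant},\qquad |\Phi-\id|+|a'-a^0|\leq\eta^{20}.$$
Then $|\Delta(t,x)|\leq\eta^{-9}\sup_{\Gamma^+}|R'|$.
\end{prop}
\begin{proof}
Equation \eqref{conj} differentiates only along the orbits of $T$, so we may solve it on each $\Gamma$. For functions and fields on $\Gamma$ that are holomorphic in $x''$, put
$$\|Y\|_0=\sum_k\sup_\Gamma|Y_{(k)}|,\qquad \|Y\|_1=\sum_k(1+|k|)\sup_\Gamma|Y_{(k)}|.$$
On functions, $\|\cdot\|_0$ is a Banach algebra norm. With $\lambda=a^0+\ell$, equation \eqref{conj} reads
$$[N_0,v]+\ell\cdot S+\Delta=E(v,\ell):=X_t(x+v)-N_0-DN_0\,v-Dv\,(\ell\cdot S).$$
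We look for $v$ with $\av v=0$ and $\ell\in\C^2$, as a fixed point of
$$(v,\ell)\mapsto\big([N_0,\cdot]^{-1}(E-\av E),\ \cP\av E\big),$$
and we set $\Delta=\av E^\perp$. By \eqref{cohom}, $[N_0,\cdot]^{-1}$ has norm at most $C\eta^{-2}$ from $\|\cdot\|_0$ to $\|\cdot\|_1$. Expand $X_t$ in a power series in $x$. We find that $\|E(0,0)\|_0\leq|t|^{d_0}$, and that $E$ is $C\eta^3$-Lipschitz for $\|\cdot\|_0$ on the ball $\|v\|_1+|\ell|\leq\eta^3$. So the map is a $\frac12$-contraction of this ball. Its iterates starting from $0$ are holomorphic on $\Omega$ and converge uniformly. This proves the first part.

For the second, apply \eqref{normalize} on the $\eta^2/2$-neighborhood of $\Gamma$. We get $\Theta'=\id+v'$ with $\av{v'}=0$ and $|v'|\leq2\eta^{20}$. By Lemma \ref{fibers}, $a'\circ\av\Phi^{-1}$ is a constant $a^0+\ell'$ on $\Gamma$, and $|\ell'|\leq C\eta^{20}$. Hence
$$[N_0,v']+\ell'\cdot S+{\cal E}=E(v',\ell'),\qquad |{\cal E}|\leq2\sup|R'|.$$
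Cauchy estimates for four derivatives along the orbits give $\|Y\|_1\leq C\eta^{-8}\sup|Y|$, the supremum being over that neighborhood. So $(v',\ell')$ lies in the ball, within $C\eta^{-2}\|{\cal E}\|_0$ of the fixed point. Since $\Delta=\av{E(v,\ell)-E(v',\ell')+{\cal E}}^\perp$, we get $|\Delta|\leq C\|{\cal E}\|_0\leq\eta^{-9}\sup|R'|$.
\end{proof}

\section{The induction process}

In this section we are in case II, and $M=200$. Suppose that $a=a^0+O(t^{m+1})$. Then, for $k\neq0$, the function $k\cdot a$ is either a unit or $t^m$ times a unit near $\{0\}\times W(\epsilon)$. So \eqref{cohom} lowers the order in $t$ by at most $2m$.

\subsection{A formal lemma}

\begin{lemm}\label{formal}
Let $Y=a\cdot S+R$ be a formal series in $t$ with coefficients holomorphic on some $W(\delta)$, where $a$ is invariant and $R=O(t^d)$. Suppose that $\Phi^*Y=\hat a_t\cdot S$ for a formal $\Phi=\id+O(t^{2m+1})$. Then $\av R^\perp=O(t^{2d-4m})$.
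\end{lemm}
\begin{proof}
By \eqref{normalize} there is $\Theta=\id+v$, with $\av v=0$ and $v$ of order $h>2m$, such that $\Theta^*Y=N'=a'\cdot S$. Here $a'$ is invariant and $a'=a^0+O(t^{m+1})$. Expanding $D\Theta\,N'=Y\circ\Theta$ gives
$$Y=N'+[N',v]+O(t^{2h}).$$
The nonzero weights and \eqref{cohom} give $h\geq\min(d,2h)-2m$, hence $h\geq d-2m$. The weight zero gives $\av Y=N'+O(t^{2h})$, and $N'^\perp=0$.
\end{proof}

\subsection{The domains}

Let $\rho>0$ be small and put $\sigma=C_0\rho^m$. The constant $C_0\geq1$ is chosen so that $|\mu-\mu_0|+|D\mu|\leq\sigma/2$ for $|t|\leq\rho$ and $x\in W(\epsilon)$. Here $D$ is the derivative in $x$. For $h\geq1$, the coefficient of $t^h$ in $X_t$ is a polynomial field of degree $h+e+1$. So there is a constant $\kappa$ such that, for all $h\geq0$, this coefficient has only weights $|k|\leq\kappa h$. Put
$$d_j=(3/2)^jd_0,\qquad K_j=4\kappa d_j,\qquad W_j=W\big((2-(2/3)^j)\epsilon\big).$$
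The distance from $W_{j+1}$ to the boundary of $W_j$ is at least $c/d_j$.

Let ${\cal F}_j$ be the set of rationals $\xi$ of denominator at most $K_j$ with $|\xi-\mu_0|\leq2\sigma$. They are $K_j^{-2}$-separated, so
$$\nu_j:=\sum_{i\leq j}\#{\cal F}_i\leq j+1+C\sigma d_j^2 .$$
Let $J$ be the largest integer with $\sigma d_J\leq c_0$. If the constant $c_0$ is small and $d_0$ is large, then
\begin{equation}\label{weights}
\sum_{j\leq J}\frac{9\nu_j}{d_j}\leq\frac1{3m},\qquad \sum_{j\geq0}\frac{9\log d_j}{d_j}\leq1 .
\end{equation}

Start with $\phi_0=\log|t/\rho|$ and $\Omega_0=\{0<|t|<\rho\}\times W_0$. Once the invariant map $a^j$ is known on $\Omega_j$, we set $\mu^j=a^j_1/a^j_2$ and
$$P_j=\prod_{i\leq j}\prod_{\xi\in{\cal F}_i}\frac{\mu^i-\xi}{3\sigma},\qquad \beta_j=\frac{|P_j|}{d_j},\qquad \phi_{j+1}=\phi_j+\frac9{d_j}\log\frac1{\beta_j},$$
$$\Omega_{j+1}=\{(t,x)\in\Omega_j:\ x\in W_{j+1},\ \phi_{j+1}(t,x)<0\}.$$

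\subsection{The estimates}

\begin{prop}\label{induction}
For $j\leq J$ there are holomorphic $\Phi_j$, $a^j$, $R_j$ on $\Omega_j$, with $a^j$ invariant and $\Phi_j^*X_t=a^j\cdot S+R_j$, such that:
\begin{enumerate}
\item $|R_j|\leq\sigma^M$, and each of $|\Phi_j-\id|$, $|a^j-a^0|$, $|D(a^j-a^0)|$ is at most $\sigma^{M-2}\sum_{i<j}1/d_i$;
\item $\Omega_j\cup(\{0\}\times W_j)$ is open, and at $t=0$ we have $R_j=O(t^{d_j})$, $a^j=a^0+O(t^{d_0})$ and $\Phi_j=\id+O(t^{d_0-2m})$;
\item the coefficient of $t^h$ in $\Phi_j^*X_t$ has only weights $|k|\leq\kappa_jh$, where $\kappa_j=\kappa\prod_{i<j}(1-2m/d_i)^{-1}\leq2\kappa$;
\item $|R_j|\leq\sigma^Me^{d_j\phi_j}$.
\end{enumerate}
\end{prop}
\begin{proof}
Points 1--3 hold for $j=0$. Assume that they hold up to $j$. Then $|\mu^i-\mu_0|+|D\mu^i|\leq\sigma$ for $i\leq j$. So every factor $g$ of $P_j$ satisfies $|g|\leq1$ and $|Dg|\leq1$, and $\beta_j\leq1/d_j$.

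\emph{Proof of point 4.} Fix $x\in W_j$. On the slice of $\Omega_j$ in the variable $t$, the function $\log|R_j|-d_j\phi_j$ is subharmonic. It is bounded above near $t=0$ by point 2. Since $\phi_{i+1}\geq\phi_i+9(\log d_i)/d_i$, an induction on $i$ shows that $\phi_j$ tends to $0$ at the other boundary points of the slice. The maximum principle and point 1 give point 4.

\emph{A neighborhood on which to work.} Let $j<J$ and $(t,x)\in\Omega_{j+1}$, and put $\beta=\beta_j(t,x)$. By definition, $d_j\phi_j<9\log\beta$ at this point, and every factor of $P_j$ has modulus at least $d_j\beta$ there. Let $G\subset W_j$ be the $\beta^3$-neighborhood of the product of $Tx'$ and the $x''$-polydisc of $W_{j+1}$.

Move from this product along a segment of length at most $\beta^3$. As long as we stay in $\Omega_j$, each $\log|g|$ changes by at most $2\beta^2/d_j$. By \eqref{weights}, $d_j\phi_j$ then changes by at most $1$, and so stays below $-1$. As $\phi_i\leq\phi_j$ for $i\leq j$, the segment cannot leave $\Omega_j$. Hence $\{t\}\times G\subset\Omega_j$, and on $G$
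$$|R_j|\leq3\sigma^M\beta^9,\qquad |k\cdot a^j|\geq c\sigma\beta\quad\text{for }0<|k|\leq K_j .$$
For the second bound, write $k\cdot a^j=k_1a_2^j(\mu^j-\xi)$ with $\xi=-k_2/k_1$. Either $\xi\in{\cal F}_j$, or $|\mu^j-\xi|\geq\sigma$. The case $k_1=0$ is clear.

\emph{The next step.} Put $B=\sum_{0<|k|\leq K_j}(R_j)_{(k)}$, and solve $[a^j\cdot S,U]=B$ by \eqref{cohom}. Since $K_j\leq C/\beta$, we have $|B|\leq C\sigma^M\beta^7$ and $|U|\leq C\sigma^{M-2}\beta^5$ on $G$. For $0\leq s\leq1$, the map $\exp sU$ therefore moves $x$ by much less than $\beta^3$, and its derivative is close to $I$. Set
$$\Phi_{j+1}=\Phi_j\circ\exp U,\qquad a^{j+1}=a^j+\cP\av{R_j}.$$
Then
$$R_{j+1}=(\exp U)^*R_j-\int_0^1(\exp sU)^*B\,ds-(\cP\av{R_j})\cdot S .$$
So $|R_{j+1}|\leq C\sigma^M\beta^7\leq\sigma^M$. Cauchy's inequality bounds $a^{j+1}-a^j$ and its derivative by $C\sigma^M\beta^6$. This proves point 1 for $j+1$.

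\emph{The behavior at $t=0$.} Each factor of $P_j$ is a unit or $t^m$ times a unit. By \eqref{weights}, $\phi_{j+1}\leq\frac23\log|t|+O(1)$ as $t\to0$, locally uniformly in $x$. This gives the openness in point 2. We have $U=O(t^{d_j-2m})$, so
$$R_{j+1}=\av{R_j}^\perp+\sum_{|k|>K_j}(R_j)_{(k)}+O(t^{2d_j-2m}).$$
The first term is $O(t^{2d_j-4m})$ by Lemma \ref{formal}, applied with $\Phi=\Phi_j^{-1}\circ\hat\Phi_t$. The second is $O(t^{2d_j})$ by point 3. Since $2d_j-4m\geq d_{j+1}$, point 2 follows. Finally, the coefficient of $t^h$ in $U$ vanishes unless $h\geq d_j-2m$, and has only weights $|k|\leq\kappa_j(h+2m)\leq\kappa_{j+1}h$. The bound $|k|\leq\kappa_{j+1}h$ is stable under Lie brackets, which gives point 3.
\end{proof}

\section{Proof of the existence of the invariant analytic sets}\label{sec-exist}

\subsection{The counter-term vanishes}

In case I, $\Omega$ contains a punctured disc times $W(3\epsilon)$. Apply Proposition \ref{counter} to truncations of $\hat\Phi_t$ and $\hat a_t$ of high order. It shows that $\Delta=O(t^h)$ for every $h$. Hence $\Delta=0$.

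In case II, fix $x\in W(3\epsilon)$ and put $z=\mu(t,x)-\mu_0=t^m(\mu_m(x)+O(t))$.

\begin{lemm}\label{vanish}
There is $Y\geq1$, independent of $x$, such that $\Delta(t,x)=0$ whenever $t$ is small and $|\Im z|>Y|z|^2$.
\end{lemm}
\begin{proof}
Put $w=\pm\ii/z$, with the sign for which $\Re w=|\Im z|/|z|^2$. For $Y$ large, each of the $m$ inverse branches $t(w)$ is holomorphic on $\Re w\geq Y$. There, $|t|^m$ is comparable to $1/|w|$, and $|\Im z|\geq|w|^{-2}$ is much larger than $\eta$. So $(t(w),x)\in\Omega$.

Fix such a $w$ and put $s=|w|/\Re w\geq1$. Choose $\rho$ so that $\sigma=C_1(|w|\Re w)^{-1/2}$, with $C_1$ a large constant. This is small when $Y$ is large. We have
$$(\rho/|t|)^m\geq cC_1s^{1/2},\qquad \sigma/|\Im z|=C_1s^{3/2},\qquad \sigma\leq CC_1|t|^{m/2}.$$
The last bound gives $\sigma^{M-2}\leq\eta^{21}$.

We claim that $\{t\}\times\Gamma^+\subset\Omega_j$, with $\phi_j\leq-1$ there, for all $j\leq J$. Suppose this is known for all indices $i<j$. For these, $|\Im\mu^i|\geq|\Im z|/2$ on $\Gamma^+$. So each factor of $P_i$ has modulus at least $(6C_1s^{3/2})^{-1}$. By \eqref{weights},
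$$\phi_j\leq-\frac1m\log(cC_1s^{1/2})+1+\frac1{3m}\log(6C_1s^{3/2})=-\frac2{3m}\log C_1+C .$$
This is at most $-1$ for large $C_1$, which proves the claim.

Since $d_J\geq c/\sigma$, Propositions \ref{induction} and \ref{counter} now give
$$|\Delta(t(w),x)|\leq\eta^{-9}\sigma^Me^{-d_J}\leq\exp\big(-c\sqrt{|w|\Re w}\,\big).$$
Let $f(\zeta)$ be a component of $\Delta(t(Y+\zeta),x)$. It is holomorphic and bounded on $\Re\zeta\geq0$. For $0<\delta<1$, we have $|f(\zeta)e^{c\zeta/\sqrt\delta}|\leq1$ on the two rays $\Re\zeta=\delta|\zeta|$. These rays bound a sector of opening less than $\pi$. By the Phragm\'en--Lindel\"of principle, the inequality holds in the sector. Letting $\delta\to0$ gives $f=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}

Put ${\cal W}(\delta)=W(\delta)$ in case I, and ${\cal W}(\delta)=W(\delta)\cap\{|\Im\mu_m|>\delta\}$ in case II. For $t=r>0$ small, we have shown that $\Delta=0$ on ${\cal W}(3\epsilon)$. This set contains a fixed neighborhood of ${\cal W}={\cal W}(4\epsilon)\cap D_1$, and $|v|\leq r^{9m}$ on it. So on ${\cal W}$ the map $\Theta$ is injective and $C^1$-close to the identity, and $\Theta^*X_r=\lambda\cdot S$.

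The set ${\cal W}$ is cut out in $D_1$ by invariant functions, so it is a union of fibers. By Lemma \ref{fibers}, $\lambda$ is constant on them. In case I, $\Im\mu_0$ is not identically zero. In case II the same holds for $\Im\mu_m$, since $\mu_m$ is nonzero and homogeneous of positive degree. Hence the volume of ${\cal W}$ tends to that of $D_1$ as $\epsilon\to0$. It remains to put ${\cal W}_r=r{\cal W}$, to undo the rescaling and the polynomial change of coordinates, and to rename $\epsilon$.\qed

\section{Simple fractions with resonant poles}\label{sec-frac}

The notation now starts afresh. Fix real numbers $\omega_2,\omega_3,\nu$ and a large integer $j_0$, and put
$$\omega(s)=(1,\ \omega_2+s,\ \omega_3+s^2).$$

\subsection{The poles}

For $j\geq j_0$, call $\tau$ {\bf $j$-admissible} if $|\tau|\leq2$, $\Im\tau\geq2^{-j-3}$, and there is $k\in\Z^3$ with $k_3=2^{7j}$ and
\begin{equation}\label{root}
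k\cdot\omega(s)+\nu=k_3(s-\tau)(s-\bar\tau).
\end{equation}
Then $|k|\leq C2^{7j}$.

Every $w$ with $|w|\leq1$ and $\Im w\geq2^{-j-2}$ lies within $10\cdot2^{-6j}$ of such a point. Indeed, by rounding $k_2$ and then $k_1$, we can make $(k\cdot\omega(s)+\nu)/k_3$ differ from $(s-w)(s-\bar w)$ by at most $2\cdot2^{-7j}$ for $|s|\leq2$. Rouch\'e's theorem then applies on the circle $|s-w|=10\cdot2^{-6j}$.

Starting from the empty set, obtain $\cT_j^+$ from $\cT_{j-1}^+$ by adding $j$-admissible points for as long as the set stays $2^{-5j}$-separated. Let $\cT_j$ be the union of $\cT_j^+$ and its complex conjugate. Put $\cT^+=\bigcup\cT_j^+$ and $\cT=\bigcup\cT_j$. For $\tau\in\cT^+$, let $j(\tau)$ be the step at which it was added and $k_\tau$ its vector in \eqref{root}. Set
$$c_\tau=\exp\big(-j(\tau)^2\,2^{7j(\tau)}\big).$$
We give $\bar\tau$ the same data as $\tau$. The set $\cT_j$ is $2^{-5j}$-separated and has at most $C2^{10j}$ points. In particular,
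\begin{equation}\label{sep}
|\tau-\tau'|\geq2^{-5j(\tau)-5j(\tau')}\qquad(\tau\neq\tau').
\end{equation}
By maximality, every $w$ as above is within $2\cdot2^{-5j}$ of $\cT_j^+$. So every disc of radius $2^{-j}$, centered in $|w|\leq3/4$, contains between $c2^{8j}$ and $C2^{8j}$ points of $\cT_j$.

\subsection{The series}

For a family $A=(A_\tau)_{\tau\in\cT}$, put $\|A\|=\sum|A_\tau|\exp(2^{8j(\tau)})$. For $q\geq1$, let $U_q$ be the closed annulus $\big|\,2^q|s|-1\big|\leq1/10$. These annuli are disjoint.

\begin{lemm}\label{wolff}
There is a family $A^q$, supported in $U_q$ and with $\|A^q\|<\infty$, such that for $s\notin U_q$
$$\sum_\tau\frac{A^q_\tau}{s-\tau}=\begin{cases}1/s&\text{if }|s|>2^{-q},\\ 0&\text{if }|s|<2^{-q}.\end{cases}$$
\end{lemm}
\begin{proof}
The right side is $\int d\sigma(w)/(s-w)$, where $\sigma$ is the measure $dw/(2\pi\ii w)$ on $|w|=2^{-q}$. Choose $j_1\geq j_0$ large, so that in particular $\sum_{j\geq j_1}2^{-j/2}<2^{-q}/20$. Put $\sigma_{j_1}=\sigma$.

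Suppose that $\sigma_j$ has been constructed, and let $w$ be in its support. Let $P$ be the monic polynomial whose roots are the $N$ points of $\cT_j$ within $2^{-j}$ of $w$. Lagrange's formula gives
$$\frac1{s-w}=\sum_{P(\tau)=0}\frac{\ell_\tau(w)}{s-\tau}+\frac{P(w)}{P(s)(s-w)},\qquad \ell_\tau(w)=\prod_{\tau'\neq\tau}\frac{w-\tau'}{\tau-\tau'} .$$
The $i$-th nearest neighbor of $\tau$ is at distance at least $c\sqrt i\,2^{-5j}$. Using $x^N/\sqrt{N!}\leq e^{x^2/2}$, we get
$$|\ell_\tau(w)|\leq\frac{(C2^{4j})^{N-1}}{\sqrt{(N-1)!}}\leq\exp(C2^{8j}).$$
By Cauchy's formula, outside the circle $|\zeta-w|=2^{-j/2}$ the remainder is the integral of $1/(s-\zeta)$ against a measure on that circle. Its mass is at most $(2\cdot2^{-j/2})^N\leq\exp(-cj2^{8j})$.

Now integrate in $w$ against $\sigma_j$. For $s\notin U_q$, this writes $\int d\sigma_j(w)/(s-w)$ as the sum of two terms. The first is a sum of fractions with poles in $\cT_j\cap U_q$, whose coefficients total at most $\exp(C2^{8j})\|\sigma_j\|$ in modulus. The second is $\int d\sigma_{j+1}(w)/(s-w)$, where $\sigma_{j+1}$ is carried by the $2^{-j/2}$-neighborhood of the support of $\sigma_j$, and
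$$\|\sigma_{j+1}\|\leq\exp(-cj2^{8j})\|\sigma_j\|.$$
Hence $\sum_j\exp(C'2^{8j})\|\sigma_j\|<\infty$ for every $C'$. Adding the fractions from all steps proves the lemma.
\end{proof}

Let $\beta_1,\beta_2$ be real numbers. Choose a strictly decreasing sequence $\Sigma_q\to0$ such that $\Sigma_q\|A^q\|\leq2^{-q}$, and such that $\beta_i-\Sigma_q$ is rational when $q\equiv i\pmod2$. For $i=1,2$, put
$$A_{i,\tau}=\sum_{q\equiv i\ (2)}(\Sigma_q-\Sigma_{q+2})A^q_\tau,\qquad F_i(s)=\sum_\tau\frac{A_{i,\tau}}{s-\tau}.$$
Then $\|A_i\|<\infty$, and we have the following two properties.
\begin{itemize}
\item[(F1)] $\sum_\tau A_{i,\tau}\tau^{-h}=0$ for all $h\geq1$. Indeed, the sum converges absolutely because $|\tau|\geq2^{-j(\tau)-3}$, and the series of Lemma \ref{wolff} vanishes near $0$.
\item[(F2)] For each $s\neq0$ there is an index $i$ such that $s$ is at positive distance from the poles of $F_i$, and $sF_i(s)=\Sigma_q$ for some $q\equiv i\pmod 2$. Indeed, $s$ lies in at most one annulus, and we take $i$ of the other parity.
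\end{itemize}

\section{A formally integrable vector field without invariant fibers}

We prove Theorem \ref{thB}, first for $l=3$. Take $\nu=0$ in Section \ref{sec-frac}. On $\C^7$ with coordinates $(x_0,x_1,x_2,x_3,y,v_1,v_2)$, put
$$S_j=x_j\partial_{x_j}-(x_0\partial_{x_0}+y\partial_y+v_1\partial_{v_1}+v_2\partial_{v_2}),\qquad j=1,2,3.$$
The resonant monomials are the products of $x_1x_2x_3$ with $x_0$, $y$, $v_1$ and $v_2$. They are algebraically independent. Let $u=x_0x_1x_2x_3$ and $X_0=\omega(u)\cdot S$, which is nondegenerate. Let $a_0(u)$ be minus the sum of the components of $\omega(u)$.

\subsection{The construction}

For $k\in\Z^3$, the monomial $m_k=x_1^{k_1}x_2^{k_2}x_3^{k_3}u^{|k|}$ has degree between $|k|$ and $7|k|$. It satisfies $X_0m_k=(k\cdot\omega(u))m_k$ and $m_km_{-k}=u^{2|k|}$. Put
$$f=\sum_{\tau\in\cT^+}c_\tau m_{k_\tau},\qquad X_1=X_0+x_0f\partial_y,\qquad {\cal D}h=X_1h-a_0(u)h .$$
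For $\tau\in\cT$, put
$$h_\tau=\frac{m_{-k_\tau}}{c_\tau\tau^{2|k_\tau|}}\Big(y-x_0\sum_{\tau'\in\cT^+\setminus\{\tau,\bar\tau\}}\frac{c_{\tau'}m_{k_{\tau'}}}{k_{\tau'}\cdot\omega(\tau)}\Big).$$
The function $f$ is entire. By \eqref{root} and \eqref{sep}, so is $h_\tau$, and on each polydisc
\begin{equation}\label{hbound}
|h_\tau|\leq C\exp\big(2j(\tau)^2\,2^{7j(\tau)}\big),
\end{equation}
with $C$ independent of $\tau$. On the hypersurface $u=\tau$, the operator ${\cal D}$ sends the expression in parentheses to $c_\tau x_0m_{k_\tau}$, and $X_1m_{-k_\tau}=0$. So ${\cal D}h_\tau=x_0$ there. Hence
$$g_\tau=\frac{{\cal D}h_\tau-x_0}{u-\tau}$$
is entire. It satisfies \eqref{hbound} too, by the maximum principle on large polydiscs. Since $\|A_i\|<\infty$, the functions $g_i=\sum_\tau A_{i,\tau}g_\tau$ are entire. We define
$$X=X_1+g_1\partial_{v_1}+g_2\partial_{v_2}.$$
With $H_i=\sum_\tau A_{i,\tau}h_\tau/(u-\tau)$, we have $g_i={\cal D}H_i-x_0F_i(u)$. Therefore, where $u$ is away from the poles of $F_i$,
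\begin{equation}\label{drift}
X\big(x_1x_2x_3(v_i-H_i)\big)=-uF_i(u).
\end{equation}

\subsection{The formal normal form}

Expand each $1/(u-\tau)$ in powers of $u$. Then $H_i$ becomes a formal series $\hat H_i$, whose coefficients are absolutely convergent sums over $\tau$. By (F1), $g_i={\cal D}\hat H_i$. Since $k_\tau\cdot\omega(0)\neq0$ by \eqref{root}, the formal series
$$\hat y=y-x_0\sum_{\tau\in\cT^+}\frac{c_\tau m_{k_\tau}}{k_\tau\cdot\omega(u)}$$
is well defined. Each of $\hat y$, $v_1-\hat H_1$ and $v_2-\hat H_2$ is annihilated by $X-a_0(u)$. So in the coordinates $(x_0,\dots,x_3,\hat y,v_1-\hat H_1,v_2-\hat H_2)$, the field $X$ is $X_0$. This change of coordinates differs from the identity by terms of order at least $2^{7j_0}$. Taking $j_0$ large gives point 1.

\subsection{The fibers do not persist}

Let $\Theta$ and $\lambda$ be as in point 2, and let $x$ be in the domain of $\Theta$. The smooth map $\gamma(\theta)=\Theta(\theta x)$, defined for $\theta\in T$, satisfies
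$$-\ii\lambda\cdot\partial_\theta(\phi\circ\gamma)=(X\phi)\circ\gamma$$
for holomorphic $\phi$. Let $T'$ be the subtorus whose Lie algebra is the annihilator of $\{k\in\Z^l:k\cdot\lambda=0\}$. Then $\lambda$ lies in the complexified Lie algebra of $T'$.

Since $Xu=0$, the function $u\circ\gamma$ has only Fourier modes with $k\cdot\lambda=0$. So it is a constant $s$ on $T'$. Suppose that $s\neq0$, and choose $i$ by (F2). By \eqref{drift}, there is a function $\phi$, holomorphic near $\{u=s\}$, with $-\ii\lambda\cdot\partial_\theta(\phi\circ\gamma)=-\Sigma_q\neq0$ on $T'$. But the left side has mean zero over $T'$. Hence $u(\Theta(x))=0$.

For $l>3$, add variables $z_4,\dots,z_l$, put $S_j=z_j\partial_{z_j}$, and add $\sum_{j\geq4}(\omega_j+u^{j-1})S_j$ to both $X_0$ and $X$. The resonant monomials and the arguments above are unchanged.\qed

\section{What becomes of the tori of the classical KAM theorem?}

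We prove Theorem \ref{thC}. After adding terms linear in extra actions, permuting the coordinates and rescaling time, it suffices to treat
$$d=7,\qquad\omega_0=(\omega_*,1,\omega_2,\omega_3,\nu,\beta_1,\beta_2).$$
We use Section \ref{sec-frac} with these numbers. As in \cite{EFK,FF}, one action serves as a parameter. The idea of making two frequencies locally constant in turn comes from the smooth example of \cite{EFK}.

\subsection{A family of flows on the four-dimensional torus}

\begin{lemm}\label{flow}
There is a real analytic family $V_s=\omega(s)\cdot\partial_\theta+\Upsilon(s,\theta,y)\partial_y$ on $\TT^3\times\TT$, with $\Upsilon$ affine in $s$, such that:
\begin{enumerate}
\item $V_0$ is analytically conjugate to the constant field $(\omega(0),\nu)$;
\item for each $\tau\in\cT$ there is a function $h_\tau$ with $V_\tau h_\tau=1$, which is holomorphic and satisfies \eqref{hbound} on a fixed complex neighborhood of the torus.
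\end{enumerate}
\end{lemm}
\begin{proof}
We use the dressing method of soliton theory \cite{ZS}. Work with bounded holomorphic functions on $|\Im\theta|<1$, and write $f^*(\theta)=\overline{f(\bar\theta)}$. For a column $p=(p_1,p_2)$, put $p^\dagger=(p_2^*,p_1^*)$. Let ${\bf e}_1,{\bf e}_2$ be the standard basis, and $e_\tau=c_\tau e^{\ii k_\tau\cdot\theta}$. The sum $\sum_{\cT^+}2^{10j(\tau)}\|e_\tau\|$ is as small as we wish if $j_0$ is large.

\emph{Finitely many poles.} Let $\tau,\tau'$ range over $\cT_J^+$. Since $|\tau-\bar\tau'|\geq\Im\tau'$, the equations
$$p_\tau={\bf e}_2+\sum_{\tau'}\frac{e_{\tau'}^*p_{\tau'}^\dagger}{\tau-\bar\tau'}$$
have a unique solution, by contraction, and it is uniformly close to ${\bf e}_2$. Put
$$b(s)={\bf e}_1+\sum_\tau\frac{e_\tau p_\tau}{s-\tau},\qquad \tilde b(s)=b(\bar s)^\dagger,\qquad B=(b,\tilde b).$$
Then $\tilde b(\tau)=p_\tau$. So near $s=\tau$,
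$$B=B_\tau\begin{pmatrix}1&0\\ e_\tau/(s-\tau)&1\end{pmatrix},\qquad B_\tau=\Big(b-\frac{e_\tau\tilde b}{s-\tau},\ \tilde b\Big),$$
with $B_\tau$ holomorphic at $\tau$. Also $B(\bar s)^*=\varsigma B(s)\varsigma$, where $\varsigma$ exchanges the two coordinates. Hence $\det B$ has no poles, and it equals $1$.

Put ${\cal L}_s=\omega(s)\cdot\partial_\theta$ and $\Lambda=\operatorname{diag}(\ii\nu/2,-\ii\nu/2)$, and define $A(s,\theta)$ by
\begin{equation}\label{gauge}
AB={\cal L}_sB+B\Lambda .
\end{equation}
Near $\tau$ this is equivalent to
\begin{equation}\label{gauge2}
AB_\tau={\cal L}_sB_\tau+B_\tau\begin{pmatrix}\ii\nu/2&0\\ \kappa_\tau(s)e_\tau&-\ii\nu/2\end{pmatrix},\qquad \kappa_\tau(s)=\ii\,\frac{k_\tau\cdot\omega(s)+\nu}{s-\tau}.
\end{equation}
By \eqref{root}, $\kappa_\tau$ is a polynomial and $|\kappa_\tau(\tau)|\geq1$. So $A$ has no pole at $\tau$. As $A(\bar s)^*=\varsigma A(s)\varsigma$, it has none at $\bar\tau$. At infinity $B=I+O(1/s)$, so $A=O(s)$. Therefore $A$ is affine in $s$. It has trace zero, and lies in $\mathfrak{su}(1,1)$ for real $s$ and $\theta$.

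\emph{Passage to the limit.} Let $J\to\infty$. The $p_\tau$ converge uniformly. So $B(s)$ converges at $s=0$ and for $|s|\geq3$, and the two coefficients of $A$ converge on $|\Im\theta|\leq1/2$. The second column of $B_\tau(\tau)$ is $p_\tau$, and the first is
$${\bf e}_1+\sum_{\tau'\neq\tau}\frac{e_{\tau'}p_{\tau'}}{\tau-\tau'}-e_\tau\,\partial_s\tilde b(\tau).$$
By \eqref{sep}, it converges and has norm at most $C2^{5j(\tau)}$. Thus \eqref{gauge} at $s=0$, and \eqref{gauge2} at $s=\tau$, hold in the limit.

\emph{The flow.} Let $V_s$ be the field induced by the system $\dot\theta=\omega(s)$, $\dot\zeta=A\zeta$ in the variables $\theta$ and $e^{\ii y}=\zeta_1/\zeta_2$. That is,
$$\ii\Upsilon=A_{11}-A_{22}+A_{12}e^{-\ii y}-A_{21}e^{\ii y},$$
and $\Upsilon$ is real for real arguments. The matrix $B(0,\theta)\in SU(1,1)$ gives point 1.

At $s=\tau\in\cT^+$, put $\xi=B_\tau(\tau)^{-1}\zeta$. By \eqref{gauge2} and \eqref{root},
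$$\dot\xi_1=\tfrac{\ii\nu}2\xi_1,\qquad \dot\xi_2=\kappa_\tau(\tau)e_\tau\xi_1-\tfrac{\ii\nu}2\xi_2,\qquad \dot e_\tau=-\ii\nu e_\tau .$$
Hence $h_\tau=\xi_2/(\kappa_\tau(\tau)e_\tau\xi_1)$, which is a function of $(\theta,y)$, satisfies $V_\tau h_\tau=1$. Take $\zeta=(e^{\ii y},1)$. Then $\xi_1$ is close to $e^{\ii y}$, because $p_\tau$ is close to ${\bf e}_2$. This gives \eqref{hbound} for $|\Im\theta|,|\Im y|\leq1/2$. For $\bar\tau$ we take the conjugate function.
\end{proof}

\subsection{Proof of Theorem \ref{thC}}

For $i=1,2$, put
$$g_i(s,\theta,y)=s\,\Re\sum_{\tau\in\cT}A_{i,\tau}\,\frac{V_s-V_\tau}{s-\tau}\,h_\tau .$$
This is a polynomial in $s$ whose coefficients are real analytic on $\TT^4$. Let $\psi=(\theta,y,\phi_1,\phi_2)\in\TT^6$ have conjugate actions $(I,Y,J_1,J_2)$, and let $s$ be the action of a seventh angle. For a real analytic function $U$ on $\TT^6$, consider
$$H=\omega_*s+\omega(s)\cdot I+\Upsilon Y+\sum_{i=1}^2(\beta_i+g_i)J_i+s^2U(\psi).$$
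By point 1 of Lemma \ref{flow}, the cotangent lift of an analytic diffeomorphism of $\TT^7$ brings $H$ to the form $\omega_0\cdot r+O(r^2)$. This lift preserves bounded sets and Lebesgue measure.

The action $s$ is conserved and the flow is complete. The angles $\psi$ follow the field $V_s+\sum(\beta_i+g_i)\partial_{\phi_i}$, which depends neither on $U$ nor on the other actions. Moreover,
$$\dot J_i=-s^2\partial_{\phi_i}U(\psi).$$

Fix a real $s\neq0$ and choose $i$ by (F2). The function $h=s\Re\sum_\tau A_{i,\tau}h_\tau/(s-\tau)$ is real analytic on $\TT^4$, and $g_i=V_sh-\Sigma_q$. So $\phi_i-h$ rotates with the rational speed $\beta_i-\Sigma_q=p/p'$, where $p,p'$ are integers. Since $\dot\theta_1=1$, the angle $p'(\phi_i-h)-p\theta_1$ is a first integral.

Fix also the initial value of $\psi$. Let ${\bf m}$ be a weak limit point of the time averages of its forward orbit. This probability measure is carried by a level set of the first integral, which meets each circle in the $\phi_i$-direction in a finite set. So ${\bf m}$ is not invariant under the translations of $\phi_i$. Hence it has a nonzero Fourier coefficient at some $k\in\Z^6$ whose $\phi_i$-component is nonzero.

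Now take
$$U=\sum_{k\in\Z^6}e^{-|k|^2}(\xi_k\cos k\cdot\psi+\xi_k'\sin k\cdot\psi),$$
with $\xi_k,\xi_k'$ independent and uniformly distributed in $[-1,1]$. If $J_i$ stays bounded in forward time, then $\int\partial_{\phi_i}U\,d{\bf m}=0$. This is a nontrivial linear condition on the coefficients, so it has probability zero.

Boundedness of $(J_1,J_2)$ is a measurable condition on $(s,\psi,U)$. By Fubini's theorem, for almost every $U$ it fails for almost every $(s,\psi)$. Any such $U$ proves the theorem.\qed

\begin{thebibliography}{99}
\bibitem{Br} A.~D. Bruno, Analytic form of differential equations I, II, \emph{Trans. Moscow Math. Soc.} 25 (1971), 131--288; 26 (1972), 199--239.
\bibitem{CMS} C. Carminati, S. Marmi, D. Sauzin, There is only one KAM curve, arXiv:1104.2979.
\bibitem{EFK} L.~H. Eliasson, B. Fayad, R. Krikorian, Around the stability of KAM tori, \emph{Duke Math. J.} 164 (2015), 1733--1775.
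\bibitem{FF} G. Farr\'e, B. Fayad, Instabilities for analytic quasi-periodic invariant tori, arXiv:1912.01575.
\bibitem{Ga} M. Garay, The Herman conjecture, arXiv:1206.1245.
\bibitem{GS} M. Garay, D. van Straten, The Herman invariant tori conjecture, arXiv:1909.06053.
\bibitem{He} M. Herman, Some open problems in dynamical systems, \emph{Doc. Math.}, Extra Vol. ICM II (1998), 797--808.
\bibitem{Kr} R. Krikorian, On the divergence of Birkhoff normal forms, \emph{Publ. Math. IH\'ES} 135 (2022), 1--181.
\bibitem{MP} M. Mart\'in-Vega, D. Panazzolo, Bruno ideal and the variety of centers for singular germs of vector fields, arXiv:2602.13527.
\bibitem{MPS} J.~E. Massetti, M. Procesi, L. Stolovitch, Invariant sets through resonant normal form for infinite dimensional holomorphic vector fields, arXiv:2511.04379.
\bibitem{Mo} J. Moser, Convergent series expansions for quasi-periodic motions, \emph{Math. Ann.} 169 (1967), 136--176.
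\bibitem{Si} R.~V. Sibilev, A uniqueness theorem for Wolff--Denjoy series, \emph{St. Petersburg Math. J.} 7 (1996), 145--168.
\bibitem{St1} L. Stolovitch, Singular complete integrability, \emph{Publ. Math. IH\'ES} 91 (2000), 133--210.
\bibitem{St2} L. Stolovitch, Un ph\'enom\`ene de type KAM, non symplectique, pour les champs de vecteurs holomorphes singuliers, \emph{C. R. Acad. Sci. Paris} 332 (2001).
\bibitem{St3} L. Stolovitch, A KAM phenomenon for singular holomorphic vector fields, \emph{Publ. Math. IH\'ES} 102 (2005), 99--165; arXiv:math/0503749.
\bibitem{Wo} J. Wolff, Sur les s\'eries $\sum A_k/(z-\alpha_k)$, \emph{C. R. Acad. Sci. Paris} 173 (1921).
\bibitem{ZS} V.~E. Zakharov, A.~B. Shabat, Integration of nonlinear equations of mathematical physics by the method of inverse scattering II, \emph{Funct. Anal. Appl.} 13 (1979), 166--174.
\end{thebibliography}

\end{document}
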